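\documentclass[a4paper,12pt]{article}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\LND}{\operatorname{LND}}
\newcommand{\ord}{\operatorname{ord}}

\title{On the Perepechko--Zaidenberg Conjecture\\ in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that if an affine variety, of any dimension and in any characteristic,
has no non-trivial $\Ga$-action, then the identity component of its automorphism
group is an algebraic torus. This follows from a theorem on arbitrary affine
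ind-groups. In characteristic zero we also determine the identity component when
all $\Ga$-actions commute.
\end{abstract}

\section{Introduction}

Let $X$ be an irreducible affine variety over an algebraically closed field $k$.
The automorphisms of $X$ that can be joined to the identity by algebraic families
form the identity component $\Aut^\circ(X)$ of the ind-group $\Aut(X)$.
If $\dim X\ge 2$, one non-trivial $\Ga$-action is enough to make this group
infinite-dimensional. A.~Perepechko and M.~Zaidenberg (\cite{PZ}) conjectured that
if $X$ has no such action, then $\Aut^\circ(X)$ is an algebraic torus.
In terms of rings: if an affine domain $A$ has no non-trivial exponential map,
is there a single grading of $A$ on whose components all elements of
$\Aut^\circ(A)$ act by scalars? A companion conjecture, recorded in \cite{PR},
predicts that if the $\Ga$-actions on $X$ commute with one another, then
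$\Aut^\circ(X)$ is nested, that is, a direct limit of algebraic groups.
Both conjectures were made in characteristic zero.

The first conjecture was proved for normal surfaces in \cite{PZ}. It holds for
varieties of non-negative logarithmic Kodaira dimension by work of S.~Iitaka
(\cite{I}), and V.~Borovik and S.~Gaifullin (\cite{BG}) verified it for certain
varieties with a large torus action. In general, I.~Arzhantsev and S.~Gaifullin
(\cite{AG}), extending an argument of H.~Flenner and M.~Zaidenberg (\cite{FZ}),
showed that $\Aut(X)$ has a unique maximal torus when there is no $\Ga$-action.
A.~Perepechko and A.~Regeta (\cite{PR}) showed that the subgroup generated by all
connected algebraic subgroups is nested exactly when the $\Ga$-actions commute.
S.~Cantat, A.~Regeta and J.~Xie (\cite{CRX}) showed that an irreducible family of
commuting automorphisms through the identity generates an algebraic group.
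These results begin with algebraic subgroups or with commuting families.
As far as we know, it was an open question whether an affine ind-group of positive
dimension must contain any non-trivial connected algebraic subgroup
(cf.\ \cite{FK}).

Our method comes from N.~Gupta's solution of the cancellation problem in positive
characteristic (\cite{G}); see \cite{OA} and \cite{ADWW} for recent work on that
problem in characteristic zero. Gupta chooses a filtration and uses the
homogenization of Derksen, Hadas and Makar-Limanov (\cite{DHM},
cf.\ \cite[Theorem 2.4]{G}) to move an exponential map to the associated graded
ring, where it can be ruled out. We use this step to \emph{produce} an exponential
map. Take a family of automorphisms of $A$ with a pole at $s=0$, and use it to
conjugate the substitution $s\mapsto s(1+V)$ on $A\otimes k((s))$. The graded ring
of the $s$-adic filtration is $A[s,s^{-1}]$, so the leading part of the conjugated
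substitution acts on $A$ itself. It is either an exponential map or a grading.
The subgroups found in this way are analogues of those that Y.~Peterzil and
C.~Steinhorn (\cite{PS}) attached to unbounded curves in o-minimal groups, and that
were studied for linear algebraic groups in \cite{KSY}.

We show that, in every characteristic, an affine ind-group of positive dimension
contains $\Ga$ or $\Gm$ (Corollary \ref{exist}), and that a connected affine
ind-group not containing $\Ga$ is commutative and is a union of tori
(Theorem \ref{ind}). This proves the first conjecture in all dimensions and all
characteristics (Theorem \ref{pz}). We also prove the second conjecture as it was
posed, in characteristic zero (Theorem \ref{nested}); we make no claim about it in
positive characteristic.

\section{Preliminaries}

The field $k$ is algebraically closed, and tensor products are over $k$ unless
marked otherwise. We put $\cO=k[[s]]$ and $K=k((s))$. By a \emph{curve} we mean a
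smooth irreducible affine curve.

\smallskip
\noindent
{\bf Definition.}
An \emph{affine ind-group} is a group $G$ written as an increasing union
$\bigcup_{d\ge1}G_d$ of affine algebraic sets, each closed in the next, such that
for every $d$ the map $(x,y)\mapsto x^{-1}y$ is a morphism from $G_d\times G_d$ to
some $G_e$. A subset of $G$ is \emph{closed} if it meets every $G_d$ in a closed
set. A \emph{morphism} from a variety to $G$ is a morphism to some $G_d$.
The group has \emph{positive dimension} if some $G_d$ is infinite.
A \emph{cocharacter} of $G$ is a homomorphism $\Gm\to G$.

\smallskip
We assume that $1\in G_1$, and we write $G^\circ$ for the connected component of
$1$. A closed subgroup is again an affine ind-group. A homomorphism from an
algebraic group to $G$ is always understood to be a morphism. The closure of its
image is an algebraic group contained in some $G_d$, and hence the image is itself
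a closed algebraic subgroup. In particular, the image of a torus is a torus, and a
non-trivial image of $\Ga$ or $\Gm$ is isomorphic to $\Ga$ or $\Gm$ respectively.

For a $k$-algebra $R$, the set $G(R)=\bigcup G_d(R)$ is a group, functorially in
$R$. An identity between morphisms that holds on $k$-points also holds on
$R$-points. Given a closed embedding $G_d\subseteq\A^n$, an element of $G_d(K)$
lies in the subgroup $G(\cO)$ if and only if its coordinates lie in $\cO$.
Setting $s=0$ gives a homomorphism $G(\cO)\to G$, which we call \emph{reduction}.

Let $g:C\to G$ be a morphism from a curve, and let $P$ be a point at infinity of
$C$, that is, a point of its smooth completion outside $C$. A local parameter $s$
at $P$ gives an element $g_P\in G(K)$.

\begin{lem}\label{curves}
Let $G$ be an affine ind-group.
\begin{enumerate}
\item[\rm(i)] A morphism $g:C\to G$ from a curve is constant if $g_P\in G(\cO)$
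for every point $P$ at infinity.
\item[\rm(ii)] The group $G^\circ$ is generated by the images of those morphisms
from curves to $G$ whose image contains $1$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The coordinates of $g$ are regular functions on a complete curve.

(ii) The subgroup $G'$ generated by these images is a union of connected sets
containing $1$, so it is connected. Any two points of an irreducible component of
$G_d$ lie in the image of a curve, and so lie in the same coset of $G'$. Thus $G'$
meets every $G_d$ in a union of connected components. Hence $G'$ is open and
closed, and $G'=G^\circ$.
\end{proof}

Let $A=k[a_1,\dots,a_r]$ be an affine domain, and let $V_d$ be the span of the
monomials of degree at most $d$ in the $a_i$. The $k$-automorphisms $\phi$ with
$\phi(a_i),\phi^{-1}(a_i)\in V_d$ for all $i$ form a closed subset of $V_d^{2r}$.
These sets make $\Aut(A)$ an affine ind-group (cf.\ \cite{FK}), which we identify
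with $\Aut(X)$ for $X=\operatorname{Spec}A$. A morphism $C\to\Aut(A)$ is the same
as a $k[C]$-automorphism of $A\otimes k[C]$. Cocharacters of $\Aut(A)$ correspond
to $\bZ$-gradings of $A$. A torus in $\Aut(A)$ has dimension at most $\dim A$,
because a general point of $X$ has trivial stabilizer.

\smallskip
\noindent
{\bf Definition.}
An \emph{exponential map} on $A$ is the $k$-algebra homomorphism $A\to A[U]$
belonging to a homomorphism $\Ga\to\Aut(A)$, or equivalently to a $\Ga$-action on
$X$. We call $A$ and $X$ \emph{rigid} if every exponential map on $A$ is trivial.

\smallskip
The invariants of a non-trivial exponential map form a subring of transcendence
degree $\dim A-1$. In characteristic zero the exponential maps are the maps
$\exp(UD)$, where $D$ runs through the set $\LND(A)$ of locally nilpotent
derivations. The following facts are standard (see \cite{Fr}).

\begin{lem}\label{lnd}
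Let $A$ be an affine domain over a field of characteristic zero.
\begin{enumerate}
\item[\rm(i)] Let $0\ne D\in\LND(A)$, and let $F$ be the fraction field of
$\ker D$. Then $A\otimes_{\ker D}F$ is a polynomial ring $F[z]$ on which $D=d/dz$.
Moreover, $fD\in\LND(A)$ for every $f\in\ker D$.
\item[\rm(ii)] If $\phi\in\Aut(A)$ and $\phi-1$ is locally nilpotent, then
$\log\phi\in\LND(A)$ and $\phi=\exp(\log\phi)$.
\end{enumerate}
\end{lem}

\section{Main Theorems}

Let $G$ be an affine ind-group. The characteristic of $k$ is arbitrary until we
say otherwise. Fix $g\in G(K)$ and set
$$
H(s,t)=g(s)^{-1}g(t)\in G\big(k[[s,t]][(st)^{-1}]\big).
$$
Choose $e$ such that $H$ is a point of $G_e$, and choose a closed embedding
$G_e\subseteq\A^n$ that sends $1$ to the origin. For some integer $M\ge1$, the
coordinate vector of $H$ has the form
\begin{equation}\label{exp}
H(s,t)=\sum_{\alpha,\beta\ge -M}H_{\alpha\beta}\,s^\alpha t^\beta
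=\sum_{j\ge-2M}h_j(t/s)\,s^j ,
\end{equation}
where $H_{\alpha\beta}\in k^n$, and where
$h_j(\lambda)=\sum_{\alpha+\beta=j}H_{\alpha\beta}\lambda^\beta$ is a vector of
Laurent polynomials. Since $H(s,s)$ is the identity, $h_j(1)=0$ for every $j$.

Any non-zero $x,y\in\tau k[[\tau]]$ may be substituted for $s,t$ in (\ref{exp}).
The result is the point $H(x,y)=g(x)^{-1}g(y)$ of $G_e(k((\tau)))$, and
\begin{equation}\label{cocycle}
H(x,y)\,H(y,z)=H(x,z).
\end{equation}

We call $g$ \emph{Fuchsian} if $g(s)^{-1}g(\lambda s)\in G(\cO)$ for every
$\lambda\in k^*$. By (\ref{exp}), this means that $h_j=0$ for all $j<0$.
In that case we write $\chi_g(\lambda)=h_0(\lambda)\in G$ for the reduction of
$g(s)^{-1}g(\lambda s)$.

The first lemma is the homogenization step. As in \cite{DHM}, the variable
$t/s-1$ is given the least weight for which no term has negative order.

\begin{lem}\label{add}
If $g$ is not Fuchsian, then there is a non-trivial homomorphism $\Ga\to G$.
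\end{lem}
\begin{proof}
Let $J$ be the set of $j<0$ with $h_j\ne0$. It is finite and non-empty.
For $j\in J$, expand $h_j$ at $\lambda=1$:
$$
h_j(\lambda)=\gamma_j(\lambda-1)^{n_j}+\text{higher terms},\qquad
0\ne\gamma_j\in k^n,\quad n_j\ge1 .
$$
Write $\max_{j\in J}(-j/n_j)=a/b$ with positive integers $a,b$. Then
$an_j+bj\ge0$ for all $j\in J$, and equality holds on a non-empty subset $J_0$.
Put
$$
\phi(U)=\sum_{j\in J_0}\gamma_jU^{n_j}.
$$
The exponents $n_j=-bj/a$, $j\in J_0$, are distinct and positive, so $\phi$ is
not constant.

For $u\in k$, let $x_u=\tau^b(1+u\tau^a)$. Then
$x_v/x_u\equiv1+(v-u)\tau^a\pmod{\tau^{a+1}}$. Hence, for $j\in J$,
$$
h_j(x_v/x_u)\,x_u^{\,j}=\gamma_j(v-u)^{n_j}\,\tau^{an_j+bj}
+\text{higher terms}.
$$
For $j\ge0$, the term $h_j(x_v/x_u)\,x_u^{\,j}$ has order at least $a+bj>0$,
because $h_j(1)=0$. So $H(x_u,x_v)$ lies in $G_e(k[[\tau]])$, and its reduction
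is $\phi(v-u)$. In particular, $\phi$ is a morphism $\A^1\to G_e$.
Reducing the identity $H(x_0,x_u)H(x_u,x_{u+v})=H(x_0,x_{u+v})$ gives
$\phi(u)\phi(v)=\phi(u+v)$.
\end{proof}

\begin{lem}\label{mult}
If $g$ is Fuchsian, then $\chi_g$ is a cocharacter of $G$. If moreover $\chi_g$ is
trivial, then $g\in G(\cO)$.
\end{lem}
\begin{proof}
The map $\chi_g=h_0$ is a morphism $\Gm\to G_e$. Reducing the identity
$H(s,\lambda s)H(\lambda s,\lambda\mu s)=H(s,\lambda\mu s)$ shows that it is a
homomorphism.

Suppose that $\chi_g$ is trivial. Then $h_j=0$ for all $j\le0$, so
$H_{\alpha\beta}\ne0$ only if $\alpha+\beta\ge1$. For such a pair and for
$N\ge M$, we have
$$
N\alpha+(N+1)\beta=N(\alpha+\beta)+\beta\ge N-M\ge0 .
$$
Thus $H(\tau^N,\tau^{N+1})\in G(k[[\tau]])$ for all $N\ge M$.
By (\ref{cocycle}), it follows that $H(\tau^M,\tau^N)\in G(k[[\tau]])$ for all
$N\ge M$. All these elements are points of the same algebraic set $G_e$.

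Let $g\in G_d(K)$, and choose $d'\ge d$ such that multiplication is a morphism
$G_d\times G_e\to G_{d'}$. The equation
$$
g(\tau^N)=g(\tau^M)\cdot H(\tau^M,\tau^N)
$$
expresses the coordinates of $g(\tau^N)$ in $G_{d'}$ as fixed polynomials in the
coordinates of the two factors. The first factor does not depend on $N$, and the
second has coordinates in $k[[\tau]]$. So the coordinates of $g(\tau^N)$ have
poles of order bounded independently of $N$. A pole of order $m\ge1$ in a
coordinate of $g$ would give a pole of order $mN$. Hence $g\in G(\cO)$.
\end{proof}

\begin{cor}\label{exist}
An affine ind-group of positive dimension contains a closed subgroup isomorphic to
$\Ga$ or to $\Gm$.
\end{cor}
\begin{proof}
There is a non-constant morphism $g$ from a curve to the group.
By Lemma \ref{curves}(i), some $g_P$ does not lie in $G(\cO)$.
Apply Lemma \ref{add} if $g_P$ is not Fuchsian, and Lemma \ref{mult} if it is.
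\end{proof}

We next study the groups in which the case of Lemma \ref{add} never occurs.

\begin{prop}\label{central}
Suppose that $G$ is connected and has no closed subgroup isomorphic to $\Ga$.
Then every element of $G(K)$ is Fuchsian, and the following hold.
\begin{enumerate}
\item[\rm(i)] The image of every cocharacter of $G$ is central.
\item[\rm(ii)] For every $g\in G(K)$, we have $\chi_g(s)^{-1}g\in G(\cO)$.
\end{enumerate}
\end{prop}
\begin{proof}
The first assertion is Lemma \ref{add}.

(i) We first show that any two cocharacters $\chi,\chi'$ commute.
For $g=\chi'(s)\chi(s)$ and $\lambda\in k^*$, we have
$$
g(s)^{-1}g(\lambda s)=\chi(s)^{-1}\chi'(\lambda)\chi(s)\cdot\chi(\lambda).
$$
Since $g$ is Fuchsian, the morphism $s\mapsto\chi(s)^{-1}\chi'(\lambda)\chi(s)$
from $\Gm$ to $G$ has no pole at $0$. The same argument with $\chi^{-1}$ in place
of $\chi$ shows that it has no pole at $\infty$. So it is constant, and equal to
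its value $\chi'(\lambda)$ at $s=1$.

Now let $\chi$ be a cocharacter, and let $f:C\to G$ be a morphism from a curve
whose image contains $1$. Fix $\zeta\in k^*$ with $\zeta^m=1$ for some $m\ge1$,
and consider the morphism
$$
q:C\to G,\qquad q(c)=f(c)\chi(\zeta)f(c)^{-1}.
$$
Each $q(c)$ is a value of a cocharacter, so these elements commute with one
another. Also $q(c)^m=1$. Hence $(q(c)^{-1}q(c'))^m=1$ identically on $C\times C$.

Let $P$ be a point at infinity. Evaluating this identity at two $K$-points of $C$
gives $(q_P(s)^{-1}q_P(\lambda s))^m=1$, and reduction gives
$\chi_{q_P}(\lambda^m)=1$ for all $\lambda\in k^*$. So $\chi_{q_P}$ is trivial,
and $q_P\in G(\cO)$ by Lemma \ref{mult}. By Lemma \ref{curves}(i), $q$ is
constant. Thus every $f(c)$ commutes with $\chi(\zeta)$. Roots of unity are dense
in $\Gm$, so every $f(c)$ commutes with the image of $\chi$.
By Lemma \ref{curves}(ii), this image is central.

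(ii) Put $g'=\chi_g(s)^{-1}g$. By (i),
$$
g'(s)^{-1}g'(\lambda s)=\chi_g(\lambda)^{-1}\,g(s)^{-1}g(\lambda s).
$$
So $\chi_{g'}$ is trivial, and Lemma \ref{mult} applies.
\end{proof}

\begin{thm}\label{ind}
Let $G$ be a connected affine ind-group over an algebraically closed field of any
characteristic. If $G$ has no closed subgroup isomorphic to $\Ga$, then $G$ is
commutative, and every finite subset of $G$ lies in a closed subgroup that is an
algebraic torus.
\end{thm}
\begin{proof}
A product of finitely many central tori is a central torus. So, by
Lemma \ref{curves}(ii), it suffices to show that if $g:C\to G$ is a morphism from
a curve and $1\in g(C)$, then $g(C)$ lies in a central torus.

For each of the finitely many points $P$ at infinity, put $\chi_P=\chi_{g_P}$.
By Proposition \ref{central}(i), the images of the $\chi_P$ generate a central
torus $T$. The set $T\cdot g(C)$ lies in some $G_d$. Its closure $Z$ is an affine
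variety on which $T$ acts by multiplication. The orbits are cosets of the closed
subgroup $T$, so they are closed.

Let $\theta\in k[Z]$ be $T$-invariant. The $K$-point $\chi_P(s)^{-1}g_P$ of $Z$
lies in $Z(\cO)$ by Proposition \ref{central}(ii). Therefore
$$
\theta(g_P)=\theta\big(\chi_P(s)^{-1}g_P\big)\in\cO .
$$
So $\theta\circ g$ has no pole at infinity, and it is constant. The invariants of
a torus acting on an affine variety separate distinct closed orbits. Hence $g(C)$
lies in a single orbit, which is $T$ because $1\in g(C)$.
\end{proof}

The group $\bigcup_n\Gm^n$ shows that $G$ need not be finite-dimensional in
Theorem \ref{ind}. For groups of automorphisms, however, it is.

\begin{cor}\label{sub}
Let $A$ be an affine domain and $G$ a closed connected subgroup of $\Aut(A)$.
Then either $G$ contains a closed subgroup isomorphic to $\Ga$, or $G$ is an
algebraic torus of dimension at most $\dim A$.
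\end{cor}
\begin{proof}
Suppose that $G$ contains no $\Ga$. Tori in $G$ have dimension at most $\dim A$,
so we may choose one of largest dimension, say $T$. By Theorem \ref{ind}, any
$\phi\in G$ lies in a torus $T'$ commuting with $T$. Then $TT'$ is a torus
containing $T$, so $TT'=T$ and $\phi\in T$.
\end{proof}

We turn to the second conjecture. From here to the end of the proof of
Theorem \ref{nested}, $k$ has characteristic zero and $A$ is a non-rigid affine
domain whose $\Ga$-actions commute. Equivalently, the elements of $\LND(A)$
commute.

Let $D,D'\in\LND(A)$ be non-zero and let $f\in\ker D$. Then
$0=[D',fD]=D'(f)D$, so $f\in\ker D'$. Thus all non-zero elements of $\LND(A)$ have
the same kernel $A_0$. By Lemma \ref{lnd}(i), $A\otimes_{A_0}F=F[z]$, where $F$ is
the fraction field of $A_0$. Each element of $\LND(A)$ extends to a locally
nilpotent $F$-derivation of $F[z]$, so it has the form $f\,d/dz$ with $f\in F$.
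It follows that $\LND(A)$ is a vector space, and that
$$
\cU=\{\exp D\mid D\in\LND(A)\}
$$
is a commutative normal subgroup of $\Aut(A)$.

Let $A_n$ be the set of elements of $A$ of degree at most $n$ in $z$, with
$A_{-1}=0$. Since $A_n=\ker D^{n+1}$ for every non-zero $D\in\LND(A)$, every
automorphism of $A$ preserves each $A_n$. The graded ring
$$
B=\bigoplus_{n\ge0}A_n/A_{n-1}
$$
embeds in $F[z]$, so it is a domain. We do not assume that $B$ is finitely
generated. Call a derivation $E$ of $A$ \emph{filtered} if $E(A_n)\subseteq A_n$
for all $n$. A bar will denote the map induced on $B$ by an automorphism or by a
filtered derivation.

Fix a torus $T\subseteq\Aut(A)$ of largest dimension. It gives weight
decompositions $A=\bigoplus_wA^w$ and $B=\bigoplus_wB^w$, where $w$ runs through
the character lattice of $T$.

\begin{lem}\label{fil}
Let $E$ be a filtered derivation of $A$.
\begin{enumerate}
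\item[\rm(i)] If $\bar E$ is locally nilpotent, then $\bar E=0$.
\item[\rm(ii)] If $\bar E$ is diagonalizable with integer eigenvalues, then there
is a cocharacter $\chi$ of $T$ such that $\bar E$ acts on each $B^w$ as the scalar
$\langle\chi,w\rangle$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Induction on $n$ shows that each element of $A_n$ is killed by a power of $E$.
So $E\in\LND(A)$, and hence $E(A_n)\subseteq A_{n-1}$ for all $n$.

(ii) We use the leading term argument of \cite{FZ} and \cite{AG}.
Write $E=\sum_vE_v$, where $E_v$ is a derivation with
$E_v(A^w)\subseteq A^{w+v}$ for all $w$. The sum is finite because $A$ is finitely
generated. Each $E_v$ is filtered because each $A_n$ is $T$-stable.

Suppose that $\bar E_v\ne0$ for some $v\ne0$. Then there is a linear form on the
character lattice that attains its maximum on $\{v\mid\bar E_v\ne0\}$ at a single
point $v_0$, and is positive there. For $b\in B^w$, the component of $\bar E^{i}b$
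of weight $w+iv_0$ is $\bar E_{v_0}^{\,i}b$. The elements $\bar E^ib$ span a
finite-dimensional space, so this component vanishes for large $i$. Thus
$\bar E_{v_0}$ is non-zero and locally nilpotent, contrary to (i).
Hence $\bar E=\bar E_0$.

By induction on $n$, each element of $A_n$ is killed by a product of operators
$E_0-j$ with $j\in\bZ$. So the generalized eigenspaces of the derivation $E_0$ form
a $\bZ$-grading of $A$. The corresponding cocharacter $\chi$ commutes with $T$,
since $E_0$ does. By the choice of $T$, the image of $\chi$ lies in $T$.
Therefore $E_0-\langle\chi,w\rangle$ is locally nilpotent on $A^w$. As
$\bar E_0$ is diagonalizable, it equals $\langle\chi,w\rangle$ on $B^w$.
\end{proof}

For the next two results, let $g:C\to\Aut(A)$ be a morphism from a curve, with
$g(c_0)=1$ for some $c_0\in C$. It induces a $k[C]$-automorphism $\bar g$ of
$B\otimes k[C]$. At a point $P$ at infinity, an element of $B\otimes K$ is a
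Laurent series in $s$ whose coefficients lie in a finite-dimensional subspace of
$B$. We write $\ord_P$ for its order.

\begin{lem}\label{orders}
The automorphism $\bar g$ preserves each $B^w\otimes k[C]$. For each point $P$ at
infinity there is a cocharacter $\chi_P$ of $T$ such that
$$
\ord_P\bar g(b)=-\langle\chi_P,w\rangle\qquad\text{for all } w
\text{ and all } 0\ne b\in B^w .
$$
\end{lem}
\begin{proof}
For a cocharacter $\chi$ of $T$, let $E_\chi$ be the derivation that acts on $A^w$
as $\langle\chi,w\rangle$. For $\phi\in\Aut(A)$, Lemma \ref{fil}(ii) applies to
each $\phi^{-1}E_\chi\phi$. So $\bar\phi(B^w)$ lies in a joint eigenspace of all
the $\bar E_\chi$, that is, in a single weight space. Now let $0\ne b\in B^w$.
The map $c\mapsto\overline{g(c)}(b)$ is a morphism from $C$ to a
finite-dimensional $T$-stable subspace of $B$, and its image lies in the union of
the weight spaces. Since $C$ is irreducible, the image lies in one weight space.
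Taking $c=c_0$, we see that this is $B^w$.

Fix $P$, and regard $g$ as a $K$-automorphism of $A\otimes K$. Put
$\delta=1\otimes s\frac{d}{ds}$ and $\delta'=g\delta g^{-1}$. Then
$\delta'-\delta$ is a $K$-linear derivation preserving each $A_n\otimes K$.
Since $A$ is finitely generated, we may write
$$
\delta'=\delta+\sum_{j\ge-m}s^j\xi_j
$$
for some $m$, where the $\xi_j$ are filtered derivations of $A$. The operator
induced on $B\otimes K$ is
$\bar\delta'=\bar g\delta\bar g^{-1}=\delta+\sum_j s^j\bar\xi_j$.
For every $b\in B$, it multiplies $s^j\bar g(b)$ by $j$.

Let $b\in B$ and write $\bar g^{-1}(b)=\sum_js^jb_j$. The $b_j$ lie in a
finite-dimensional space, on which the poles of $\bar g$ have bounded order.
So, for large $N$, the element
$$
b'=\sum_{|j|\le N}s^j\bar g(b_j)
$$
satisfies $\ord_P(b'-b)>0$. It also satisfies
\begin{equation}\label{kill}
\prod_{|j|\le N}(\bar\delta'-j)\,b'=0 .
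\end{equation}

Suppose that $\bar\xi_j\ne0$ for some $j<0$, and let $j_0$ be the least such $j$.
The coefficient of $s^{(2N+1)j_0}$ in (\ref{kill}) is
$\bar\xi_{j_0}^{\,2N+1}b$. As $b$ was arbitrary, $\bar\xi_{j_0}$ is locally
nilpotent, contrary to Lemma \ref{fil}(i). So $\bar\xi_j=0$ for all $j<0$.

The constant term of (\ref{kill}) now reads
$\prod_{|j|\le N}(\bar\xi_0-j)\,b=0$. Thus $\bar\xi_0$ is diagonalizable with
integer eigenvalues. By Lemma \ref{fil}(ii), it acts on each $B^w$ as
$\langle\chi_P,w\rangle$ for some cocharacter $\chi_P$ of $T$.

Finally, let $0\ne b\in B^w$, and let $s^ib''$ be the lowest term of $\bar g(b)$.
Then $0\ne b''\in B^w$. The coefficient of $s^i$ in the equation
$\bar\delta'\bar g(b)=0$ gives $i+\langle\chi_P,w\rangle=0$.
\end{proof}

\begin{prop}\label{family}
For every $c\in C$, we have $g(c)\in T\,\cU$.
\end{prop}
\begin{proof}
Fix $w$ with $B^w\ne0$. By Lemma \ref{orders}, the number
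$o_P=\ord_P\bar g(b)$ is the same for all non-zero $b\in B^w$.
The lemma also applies to the family $g^{-1}$, and gives numbers $o'_P$.
Applying $\bar g^{-1}$ term by term to the series $\bar g(b)$ shows that
$$
o_P+o'_P=\ord_P b=0 .
$$

Let $0\ne b\in B^w$. Write $\bar g(b)=\sum_ib_i\otimes f_i$, with the $b_i$
linearly independent and $0\ne f_i\in k[C]$. Each $f_i$ is regular on $C$ and has
order at least $o_P$ at each point $P$ at infinity. A principal divisor on a
complete curve has degree zero, so $\sum_Po_P\le0$. Likewise $\sum_Po'_P\le0$.
Hence $\sum_Po_P=0$, and the divisor of every $f_i$ is exactly $\sum_Po_PP$.
The $f_i$ are therefore proportional. Since $g(c_0)=1$, it follows that
$\bar g(b)\in b\otimes k[C]$.

Fix $c\in C$. We have shown that every non-zero vector of $B^w$ is an eigenvector
of $\overline{g(c)}$. So $\overline{g(c)}$ acts on $B^w$ as a scalar
$u(w)\in k^*$. Since $B$ is a domain, the weights $w$ with $B^w\ne0$ form a monoid,
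and $u(w+w')=u(w)u(w')$. As $k^*$ is divisible, $u$ extends to a homomorphism from
the character lattice of $T$ to $k^*$. Thus there is a $t\in T$ such that
$\phi=t^{-1}g(c)$ acts trivially on $B$. This means that
$(\phi-1)(A_n)\subseteq A_{n-1}$ for all $n$. By Lemma \ref{lnd}(ii),
$\phi\in\cU$.
\end{proof}

\begin{thm}\label{nested}
Let $X$ be an irreducible affine variety over an algebraically closed field of
characteristic zero. Suppose that the $\Ga$-actions on $X$ commute with one
another, and let $\cU$ be the subgroup of $\Aut(X)$ that they generate. Then
$$
\Aut^\circ(X)=T\ltimes\cU
$$
for an algebraic torus $T$. In particular, $\Aut^\circ(X)$ is nested.
\end{thm}
\begin{proof}
If $X$ is rigid, apply Corollary \ref{sub} to $\Aut^\circ(X)$. Otherwise we use
the notation above with $A=k[X]$. The group $T\,\cU$ is generated by connected
algebraic subgroups, so it lies in $\Aut^\circ(A)$. Equality follows from
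Proposition \ref{family} and Lemma \ref{curves}(ii). A non-trivial element of $T$
acts non-trivially on $B$, so $T\cap\cU=\{1\}$.

The vector space $\LND(A)$ has countable dimension, and it is the increasing union
of finite-dimensional $T$-stable subspaces $W$. Hence $\Aut^\circ(A)$ is the
increasing union of the algebraic subgroups $T\ltimes\exp W$.

It remains to check that each bounded set $G_d\cap\Aut^\circ(A)$, where
$G=\Aut(A)$, lies in one of these subgroups. Choose $d'$ with
$T\cdot G_d\subseteq G_{d'}$, and choose $n$ such that $A_n$ contains the
generators $a_i$ of $A$. If $t\exp D\in G_d$ with $t\in T$ and $D\in\LND(A)$, then
$\exp D\in G_{d'}$. The elements
$$
D(a_i)=\sum_{j=1}^n\frac{(-1)^{j-1}}{j}\,(\exp D-1)^j(a_i)
$$
therefore lie in a finite-dimensional space depending only on $d$. So all such $D$
lie in a single $W$.
\end{proof}

We conclude with the first conjecture, together with its converse.

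\begin{thm}\label{pz}
Let $X$ be an irreducible affine variety over an algebraically closed field of any
characteristic. If $X$ is rigid, then $\Aut^\circ(X)$ is an algebraic torus of
dimension at most $\dim X$. If $X$ is not rigid and $\dim X\ge2$, then
$\Aut^\circ(X)$ is infinite-dimensional.
\end{thm}
\begin{proof}
If $X$ is rigid, then the closed connected subgroup $\Aut^\circ(X)$ contains no
$\Ga$, and Corollary \ref{sub} applies.

The second statement is well known. Let $\phi:A\to A[U]$ be a non-trivial
exponential map on $A=k[X]$. For $f$ in its ring of invariants $A^\phi$, the
substitution $U=f$ gives an automorphism $\phi_f$ of $A$. The map
$f\mapsto\phi_f$ is a homomorphism on the additive group of $A^\phi$, and it is a
morphism on each finite-dimensional subspace. Its kernel is finite: if
$a\notin A^\phi$, then the non-zero polynomial $\phi(a)-a$ has only finitely many
roots in the domain $A$. Since $A^\phi$ has transcendence degree $\dim X-1\ge1$,
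the group $\Aut^\circ(X)$ contains algebraic subgroups of arbitrarily large
dimension.
\end{proof}

\end{document}
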